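\documentclass[leqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=32mm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[shortlabels]{enumitem}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fix}{\operatorname{fix}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{examples}[theorem]{Examples}
\newtheorem*{conjecture}{Markov group conjecture}
\numberwithin{equation}{section}

\subjclass[2020]{47D06, 47D07, 47B65, 60J27, 47A35}
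\keywords{Markov group conjecture; positive semigroup; norm continuity; zero--two law; uniform mean ergodicity; quasi-compactness}

\begin{document}

\title[The Markov group conjecture]{The Markov group conjecture and uniform theorems for positive semigroups of jump type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Markov group conjecture, which goes back to Kendall and Speakman in 1967: a Markov $C_0$-semigroup on $\ell^1$ that extends to a group has a bounded generator. More generally, a positive $C_0$-semigroup on an arbitrary Banach lattice has a bounded generator if and only if its operators are invertible and dominate central operators that tend strongly to the identity at time zero. The second condition, which we call jump type, is automatic on $\ell^p$ for $p<\infty$ and on $c_0$. On lattices of finite cotype it suffices that the operators are bounded below; on $c_0$ it does not.

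The same method gives a continuous-time Niiro--Sawashima theorem: a bounded semigroup of jump type on $L^p$ converges in operator norm to a finite-rank projection as soon as its Ces\`aro means do.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Positive semigroups and the operator norm}

A positive power-bounded operator on a Banach lattice is quasi-compact whenever its Ces\`aro means converge in norm to a projection of finite rank. Lin \cite{Lin78} deduced this from the theorem of Niiro and Sawashima \cite{NS66,LS68}. Gl\"uck, Hermle and Kreidler \cite{GHK24} extended the result to representations of commutative semigroups without any topology. They also pointed out that, for a $C_0$-semigroup, their notions can differ from the usual ones based on the generator. The two theories agree under norm continuity \cite[Examples~2.12 and~2.18]{GHK24}, but they disagree for the rotation group on the circle \cite[Remark~3.20]{GHK24}.

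So one would like to know when positivity forces regularity in the operator norm. In particular, can a positive semigroup on a \emph{discrete} state space resemble a rotation, in the sense of being invertible without being norm continuous? For Markov chains this is an old problem.

\begin{conjecture}
Let $(T_t)_{t\ge0}$ be a $C_0$-semigroup of stochastic operators on $\ell^1$. If $T_1$ is bijective, then the generator is bounded.
\end{conjecture}

In probabilistic terms, a standard Markov chain on a countable set whose transition matrices are invertible on $\ell^1$ should have bounded jump rates, and in particular no instantaneous states. The problem originates in papers of Kendall \cite{Ken67} and Speakman \cite{Spe67}. Partial results are due to Williams \cite{Wil69} and Cuthbert \cite{Cut75}, and Kingman included it among three unsolved problems of Markov theory \cite{Kin83}. The strongest earlier result we know is that of Gl\"uck \cite{Glu21}. He proved a universal estimate for generators that are already known to be bounded, and thereby settled the conjecture for direct sums of finite chains.

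\subsection*{Contributions: Semigroups of jump type}

We prove the conjecture, as a special case of a theorem that needs neither contractivity nor a particular space. Say that a positive $C_0$-semigroup $T$ on a Banach lattice is of \emph{jump type} if $T_t\ge\Delta_t$ for operators $0\le\Delta_t\le I$ that converge strongly to $I$ as $t\downarrow0$. On $\ell^p$ ($1\le p<\infty$) and on $c_0$, every positive $C_0$-semigroup is of this type. We show the following.
\begin{enumerate}[(i)]
\item The generator of $T$ is bounded if and only if $T$ is of jump type and $T_1$ is invertible (Theorem~\ref{thm:main}). Its norm is then at most of the order $(1+\log^+\norm{T_1^{-1}})^3$ (Proposition~\ref{prop:bound}).
\item If the lattice has finite cotype, it is enough that $T_1$ is bounded below. This fails on $c_0$, and surjectivity is not enough on $\ell^1$ (Example~\ref{exa:clocks}).
\item For bounded semigroups of jump type on $L^p$ with finite-dimensional fixed space, the two notions of uniform mean ergodicity compared in \cite[Remark~3.20]{GHK24} coincide, and they imply norm convergence of the semigroup (Theorem~\ref{thm:nisa}).
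\end{enumerate}

Here is the idea in the case of a Markov chain. Consider a state that is typically left after time $h$. If $T_1$ is bounded below, then a delay by $h$ of the chain started in this state must still be visible at time $1$. But every further sojourn of random length comparable to $h$ blurs such a delay. Hence, with probability bounded away from zero, only a few such sojourns follow. It follows that the chain spends little time in states of time scale $h$. After summing over dyadic scales, we find that it spends almost all of its time in slow states. These blur every short delay, so that $T_1(T_h-I)$, and therefore $T_h-I$, is small.

Section~\ref{sec:tools} provides order theoretic substitutes for these probabilistic steps. Section~\ref{sec:theorems} contains the theorems.

\subsection*{Conventions and notation}

Banach lattices are complex; the real case follows by complexification. We refer to \cite{MN91,Sch74} for their theory. We write $\N=\{0,1,2,\dots\}$, and $E'$ for the dual of $E$. An operator $R$ is \emph{bounded below} if $\norm{Rx}\ge c\norm{x}$ for some $c>0$ and all $x$. The notation $a\lesssim b$ means $a\le cb$, with a constant whose dependence is specified in each proof.

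\section{Holding times of positive operators}\label{sec:tools}

\subsection{Semigroups of jump type}

\begin{definition}\label{def:jump}
A positive $C_0$-semigroup $T=(T_t)_{t\ge0}$ on a Banach lattice $E$ is of \emph{jump type} if there are operators $\Delta_t\in\mathscr{L}(E)$, $t>0$, such that
\[
0\le\Delta_t\le I,\qquad \Delta_t\le T_t,\qquad \Delta_tx\to x\ \text{ as }t\downarrow0\text{ for every }x\in E.
\]
\end{definition}

\begin{examples}\label{exa:jump}
\begin{enumerate}[(i)]
\item Let $E$ be atomic with order continuous norm, for instance $c_0$ or $\ell^p$ with $1\le p<\infty$. Then every positive $C_0$-semigroup on $E$ is of jump type. Indeed, let $(e_j)$ be a maximal disjoint family of atoms with coordinate functionals $e_j'$, and let $\Delta_t$ multiply the $j$-th coordinate by $\min\{1,\pair{e_j'}{T_te_j}\}$. The required properties hold on the span of the atoms, which is dense.
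\item A positive $C_0$-semigroup on $L^p(\mu)$, $1\le p<\infty$, is of jump type if $T_tf\ge e^{-ta}f$ for all $f\ge0$ and some finite measurable function $a\ge0$. This covers jump processes on general state spaces with finite, possibly unbounded, rates.
\item If a bounded operator $A$ generates a positive semigroup $T$, then $A+\norm{A}I\ge0$ by \cite[Theorem~C-II-1.11]{Nag86}. Thus $T_t\ge e^{-t\norm{A}}I$, and $T$ is of jump type.
\end{enumerate}
\end{examples}

\subsection{A localized zero--two law}

If a Markov operator $K$ dominates $I/2$, then $\norm{K^{n+1}-K^n}\to0$. We need a version in which $K$ dominates $I/2$ only on a band $C$. The operators $Y_n$ below collect the paths that see too little of $C$.

\begin{proposition}\label{prop:zerotwo}
Let $K$ be a positive operator on a Banach lattice and let $C$ be a band projection with $K\ge C/2$. Let $r\ge4$ be an integer and $m=3r^3+1$. Then there are operators $0\le Y_n\le K^n$, $n\in\N$, such that the operators
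\[
X_n=Y_{n+1}-Y_n,\qquad R_n=K^n(K-I)-X_n
\]
have the following properties for all $n\in\N$.
\begin{enumerate}[\upshape(i)]
\item $\displaystyle\norm{R_n}\le\frac9r\max\{\norm{K^k}: 0\le k\le n+1+r^2\}$.
\item $\displaystyle\sum_{k=0}^nY_{n-k}CK^k\le4mK^{n+1}$ and $\displaystyle\sum_{k=0}^nK^{n-k}CY_k\le4mK^{n+1}$.
\item If $n\ge1$, then every vector $y$ satisfies
\[
\abs{X_ny}\le(I+K)\Big(\frac{2m}nK^n+\frac1n\sum_{k=0}^{n-1}K^{n-k}(I-C)K^k\Big)\abs{y}.
\]
\end{enumerate}
\end{proposition}

The proof uses an elementary estimate for negative binomial weights.

\begin{lemma}\label{lem:weights}
Let $r$ and $m$ be as above and $d=r^2$. Put $\nu(l)=\binom{l+m-1}{l}4^{-l}$ for $l\ge0$ and $\nu(l)=0$ for $l<0$. Then
\[
\abs{\nu(i)-\nu(i-1)}\le\frac3r\big(\nu(i-1)+\nu(i+d)+\nu(i-1-d)\big)\qquad(i\in\N).
\]
\end{lemma}

\begin{proof}
With $b=r^3$ we have
\[
\rho_j:=\frac{\nu(j)}{\nu(j-1)}=1+\frac34\cdot\frac{b-j}{j}\qquad(j\ge1).
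\]
If $\abs{i-b}\le2d$, then $i\ge b/2$ and $\abs{\rho_i-1}\le3/r$, which gives the claim.

If $i<b-2d$, then $\rho_j\ge1+\frac3{4r}$ for $i<j\le i+d$. Bernoulli's inequality yields $\nu(i+d)\ge\frac{3r}4\nu(i)$, and we have $0\le\nu(i)-\nu(i-1)\le\nu(i)$.

If $i>b+2d$, then $\rho_j\le1-\frac3{4(r+1)}\le1-\frac1{2r}$ for $i-d\le j\le i-1$. Hence
\[
0\le\nu(i-1)-\nu(i)\le\nu(i-1)\le e^{-r/2}\nu(i-1-d)\le\tfrac2r\,\nu(i-1-d).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:zerotwo}]
Put $L=C/4$, $H=KC-L$ and $G=K(I-C)$. These operators are positive and satisfy
\[
K=L+H+G,\qquad L\le H,\qquad HL=H/4,\qquad GL=0.
\]
Expand $K^n$ as the sum of all $3^n$ words of length $n$ in the letters $L,H,G$. Let $Y_n$ be the sum of those words that contain fewer than $m$ letters $H$; in particular $Y_0=I$. Clearly $Y_n\le K^aY_jK^b$ whenever $a+j+b=n$.

(i): Let $W_n=K^n-Y_n$, and $W_n=0$ for $n<0$. Cut each word that occurs in $W_n$ immediately to the left of its $m$-th letter $H$, counted from the right. The left piece is arbitrary. The right piece vanishes unless each of its maximal blocks of letters $L$ has an $H$ as its left neighbour. In that case it equals $4^{-l}$ times the word obtained by deleting its $l$ letters $L$. There are $\binom{l+m-1}{l}$ ways to distribute $l$ letters $L$ among $m$ letters $H$.

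Now let $B_j$ be the sum of the words of length $j$ in $H$ and $G$ that contain exactly $m$ letters $H$ and whose leftmost letter is $H$. Put $U_k=\sum_{j=0}^kK^{k-j}B_j\ge0$, with $U_k=0$ for $k<0$. We have shown that
\[
W_n=\sum_{l\ge0}\nu(l)U_{n-l}.
\]
Therefore $R_n=W_{n+1}-W_n=\sum_{i\ge0}(\nu(i)-\nu(i-1))U_{n+1-i}$, and Lemma~\ref{lem:weights} gives
\[
\abs{R_ny}\le\frac3r\,(W_n+W_{n+1+d}+W_{n-d})\abs{y}.
\]
As $0\le W_k\le K^k$, this proves (i).

(ii): In the sum $\sum_{k=0}^nY_{n-k}HK^k$, a word of length $n+1$ occurs once for each of its letters $H$ that has fewer than $m$ letters $H$ to its left. Thus
\begin{equation}\label{eq:last}
\sum_{k=0}^nY_{n-k}HK^k\le mK^{n+1}.
\end{equation}
Since $C\le4H$, the first inequality follows. For the second one, exchange left and right.

(iii): For $0\le k<n$ we have
\[
Y_n\le Y_{n-1-k}(L+H+G)K^k\le2Y_{n-1-k}HK^k+K^{n-k}(I-C)K^k.
\]
Average over $k$, use \eqref{eq:last} with $n-1$ in place of $n$, and note that $\abs{X_ny}\le(Y_n+Y_{n+1})\abs{y}\le(I+K)Y_n\abs{y}$.
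\end{proof}

\subsection{The diagonal of an operator on the bidual}\label{subsec:diag}

Let $E$ be a Banach lattice. Its bidual $E''$ is Dedekind complete, and the elements of $E'$ act as order continuous functionals on $E''$. If $\pi=\{P_1,\dots,P_N\}$ is a finite family of disjoint band projections on $E''$ with sum $I$, we put
\[
R_\pi=\sum_iP_iRP_i\qquad(R\in\mathscr{L}(E'')).
\]
We call the operators $S=\sum_i\pm P_i$, for all such $\pi$, \emph{sign operators}. They satisfy $\abs{Sy}=\abs{y}$, and $R_\pi$ is the average of $SRS$ over the $2^N$ sign operators associated with $\pi$.

For $K\ge0$ the net $(K_\pi)$ decreases under refinement of $\pi$. Its infimum $D$ is called the \emph{diagonal} of $K$. We have $0\le D\le K$, and $K_\pi y\downarrow Dy$ for $y\ge0$; this convergence also holds in the weak* topology. The operator $D$ commutes with all band projections, so it belongs to the centre of $E''$. It dominates every central operator $\Delta$ with $0\le\Delta\le K$, because $\Delta=\Delta_\pi\le K_\pi$.

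The centre of $E''$ is isomorphic, as an ordered algebra, to the continuous functions on an extremally disconnected compact space, and the band projections correspond to the clopen sets; see \cite[Section~3.1]{MN91}. The closure of the set $\{D>3/4\}$ thus yields a band projection $Q$ such that
\begin{equation}\label{eq:Q}
D\ge\tfrac34Q\qquad\text{and}\qquad D(I-Q)\le\tfrac34(I-Q).
\end{equation}

\begin{lemma}\label{lem:signs}
Let $K\in\mathscr{L}(E'')$ be positive with diagonal $D$, and let $C$ be a band projection with $DC\le\frac34C$. Let $y_0,\dots,y_{n-1}$ be positive vectors in the range of $C$, and let $\psi_0,\dots,\psi_{n-1}\in E'_+$. Then the following holds, where the suprema run over all sign operators.
\begin{enumerate}[\upshape(i)]
\item $\norm{y_k}\le4\sup_S\norm{(K-I)Sy_k}$ for each $k$.
\item $\sum_k\pair{\psi_k}{y_k}\le16\sup_S\sum_k\abs{\pair{\psi_k}{CS(K-I)^2Sy_k}}$.
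\end{enumerate}
\end{lemma}

\begin{proof}
(i): The net $(I-K)_\pi y_k$ converges weak* to $(I-D)y_k\ge y_k/4$. Its members have norm at most $\sup_S\norm{(K-I)Sy_k}$, and the norm is weak* lower semicontinuous.

(ii): From $K^2\ge D^2$ we get $(K^2)_\pi\ge D^2$. Hence
\[
C\big((K-I)^2\big)_\pi y_k\ \ge\ C(I-2K_\pi+D^2)y_k\ \uparrow\ (I-D)^2y_k\ \ge\ y_k/16.
\]
Apply $\psi_k$, sum over $k$, and write the left-hand side as an average over sign operators.
\end{proof}

\begin{remark}\label{rem:lit}
Some of the ingredients are classical.
\begin{enumerate}[(i)]
\item Absorbing a time shift by means of lazy steps is the idea behind coupling proofs of the zero--two law of Ornstein and Sucheston \cite{OS70}. The point of Proposition~\ref{prop:zerotwo} is that the exceptional part $Y_n$ obeys the order estimates (ii) and (iii).
\item The description of the diagonal by partitions is due to Schep \cite{Sch80}. For norm estimates of the diagonal, see Voigt \cite{Voi88}.
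\end{enumerate}
\end{remark}

\section{Uniform theorems}\label{sec:theorems}

\subsection{The Markov group theorem}

Recall that a Banach space has \emph{finite cotype} if there are $q<\infty$ and $\kappa>0$ such that $(\sum_k\norm{z_k}^q)^{1/q}$ is at most $\kappa$ times the average of $\norm{\sum_k\pm z_k}$, for all finite families $(z_k)$. This property passes to the bidual, and $L^p$ has it for $1\le p<\infty$. In a Banach lattice it implies
\begin{equation}\label{eq:cotype}
\Big(\sum_k\norm{z_k}^q\Big)^{1/q}\le\kappa\Big\lVert\sum_k\abs{z_k}\Big\rVert.
\end{equation}

\begin{theorem}\label{thm:main}
Let $T$ be a positive $C_0$-semigroup on a Banach lattice $E$. The following assertions are equivalent.
\begin{enumerate}[\upshape(a)]
\item The generator of $T$ is bounded.
\item $T$ is of jump type and $T_1$ is invertible.
\end{enumerate}
If $E$ has finite cotype, they are also equivalent to the following.
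\begin{enumerate}[\upshape(a),resume]
\item $T$ is of jump type and $T_1$ is bounded below.
\end{enumerate}
\end{theorem}

Together with Example~\ref{exa:jump}(i) this gives the conjecture and more.

\begin{corollary}\label{cor:markov}
On an atomic Banach lattice with order continuous norm, every positive $C_0$-semigroup that extends to a group has a bounded generator. On $\ell^p$, $1\le p<\infty$, it suffices that $T_1$ is bounded below. In particular, the Markov group conjecture is true.
\end{corollary}

We fix some notation for the proof. Assume that (b) holds, or that (c) holds and $E$ has cotype $q$. In case (b) we set $q=1$. Let $\theta=1/(7q)$. We denote the biadjoints of $T_t$ and $\Delta_t$ by the same symbols and work on $E''$. Implicit constants depend only on $E$ and $T$. We have $\norm{T_t}\lesssim1$ for $t\le3$. Since $T_2$ is bounded below on $E''$ and $T_2=T_{2-t}T_t$, we also have
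\begin{equation}\label{eq:below}
\norm{y}\lesssim\norm{T_ty}\qquad(0\le t\le2,\ y\in E'').
\end{equation}

The letters $h,g,\eta$ stand for numbers of the form $2^{-k}$, $k\in\N$. Let $D_h$ be the diagonal of $T_h$, and let $Q_h$ be the corresponding projection from \eqref{eq:Q}. For $P\in\mathscr{L}(E'')$ consider
\[
V_h(P)=h\sum_{k=0}^{1/h-1}T_{1-h-kh}\,P\,T_{kh}.
\]
If $P$ is a band projection, this operator measures the time spent in the band. For $\eta\le h$, grouping the terms gives
\begin{equation}\label{eq:refine}
V_\eta(P)=\frac\eta h\sum_{s\in\{0,\eta,\dots,h-\eta\}}T_{h-\eta-s}\,V_h(P)\,T_s.
\end{equation}

Given $h$, we always apply Proposition~\ref{prop:zerotwo} with $K=T_h$ and $r=\lfloor h^{-\theta}\rfloor$, and we write $n=1/h$. Choose $h_0$ such that $r\ge4$ and $r^2+1\le n$ for all $h\le h_0$. For such $h$ we have
\begin{equation}\label{eq:sizes}
m\lesssim h^{-3\theta},\qquad\norm{X_j}\lesssim1,\qquad\norm{R_j}\lesssim h^\theta\qquad(0\le j\le n).
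\end{equation}

The main step shows that little time is spent in a band whose holding time is comparable to $h$.

\begin{lemma}\label{lem:time}
Let $h\le h_0$, and let $C$ be a band projection on $E''$ such that $T_h\ge C/2$ and $D_hC\le\frac34C$. Then $\norm{V_h(C)}\lesssim h^\theta$.
\end{lemma}

\begin{proof}
Let $x\in E''_+$ with $\norm{x}\le1$, and put $y_k=CK^kx$ for $0\le k<n$. For any sign operators $S_k$, the vectors $z_k=X_{n-1-k}S_ky_k$ satisfy $\abs{z_k}\le(Y_{n-k}+Y_{n-1-k})CK^kx$. So Proposition~\ref{prop:zerotwo}(ii) gives
\begin{equation}\label{eq:z}
\Big\lVert\sum_k\abs{z_k}\Big\rVert\le4m\,\norm{(K^{n+1}+K^n)x}\lesssim m.
\end{equation}

\emph{Case} (c). By Lemma~\ref{lem:signs}(i) we can choose $S_k$ with $\norm{y_k}\le5\norm{(K-I)S_ky_k}$. Then \eqref{eq:below} and \eqref{eq:sizes} yield
\[
\norm{y_k}\lesssim\norm{K^{n-1-k}(K-I)S_ky_k}\lesssim\norm{z_k}+h^\theta.
\]
By H\"older's inequality, \eqref{eq:cotype} and \eqref{eq:z},
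\[
\norm{V_h(C)x}\lesssim h\sum_k\norm{y_k}\lesssim h^{1/q}m+h^\theta\lesssim h^\theta.
\]

\emph{Case} (b). Let $x'\in E'_+$ with $\norm{x'}\le1$, and put $\psi_k=x'\circ K^{n-1-k}\in E'_+$. By Lemma~\ref{lem:signs}(ii),
\begin{equation}\label{eq:bilinear}
\pair{x'}{V_h(C)x}=h\sum_k\pair{\psi_k}{y_k}\le16h\sup_S\sum_k\abs{\pair{\psi_k}{CS(K-I)^2Sy_k}}.
\end{equation}
Fix $S$ and take $S_k=S$ for all $k$. The operator $B=K^{-(n-1)}=T_hT_1^{-1}$ satisfies $\norm{B}\lesssim1$, and for every $k$ we have
\[
(K-I)^2=(X_k+R_k)\,B\,(X_{n-1-k}+R_{n-1-k}).
\]
Put $\varphi_k=\psi_k\circ CSX_k\in E'''$. By \eqref{eq:sizes}, the $k$-th pairing on the right of \eqref{eq:bilinear} differs from $\pair{\varphi_k}{Bz_k}$ by $O(h^\theta)$. Moreover, $\abs{\varphi_k}\le x'\circ K^{n-1-k}C(Y_k+Y_{k+1})$, so the second inequality in Proposition~\ref{prop:zerotwo}(ii) gives $\norm{\sum_k\abs{\varphi_k}}\lesssim m$.

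Choose unimodular $\alpha_k$ with $\alpha_k\pair{\varphi_k}{Bz_k}\ge0$, and let $\varepsilon_k$ be independent symmetric random signs. As $B$ does not depend on $k$,
\[
\sum_k\abs{\pair{\varphi_k}{Bz_k}}
=\mathbb{E}\Big\langle\sum_k\varepsilon_k\alpha_k\varphi_k,\;B\sum_k\varepsilon_kz_k\Big\rangle
\le\norm{B}\,\Big\lVert\sum_k\abs{\varphi_k}\Big\rVert\,\Big\lVert\sum_k\abs{z_k}\Big\rVert\lesssim m^2.
\]
Hence $\pair{x'}{V_h(C)x}\lesssim hm^2+h^\theta\lesssim h^{1-6\theta}+h^\theta$, and $1-6\theta=\theta$.

In both cases the assertion follows because $V_h(C)$ is positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a)$\Rightarrow$(b) follows from Example~\ref{exa:jump}(iii), and (b)$\Rightarrow$(c) is trivial. We prove (b)$\Rightarrow$(a) and, for finite cotype, (c)$\Rightarrow$(a) simultaneously. Fix $h\le h_0$ and $x\in E$ with $\norm{x}\le1$.

\emph{Step 1: Little time is spent outside $Q_h$.} For $g\le h$ let $J_g=Q_{g/2}(I-Q_g)$. By \eqref{eq:Q},
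\[
T_g=T_{g/2}^2\ge\tfrac9{16}Q_{g/2}\ge\tfrac12J_g\qquad\text{and}\qquad D_gJ_g\le\tfrac34J_g.
\]
So Lemma~\ref{lem:time} and \eqref{eq:refine} give $\norm{V_\eta(J_g)}\lesssim g^\theta$ for all $\eta\le g$.

Next, $I-Q_g\le J_g+(I-Q_{g/2})$. Since $\Delta_\eta\le D_\eta$, it also follows from \eqref{eq:Q} that $I-Q_\eta\le4(I-\Delta_\eta)$. For $\eta<h$ we conclude that
\[
I-Q_h\le\sum_{\eta<g\le h}J_g+4(I-\Delta_\eta).
\]
Summing the geometric series, we obtain
\[
\big\lVert V_\eta(I-Q_h)\abs{x}\big\rVert\lesssim h^\theta+\sup_{0\le t\le1}\big\lVert(I-\Delta_\eta)T_t\abs{x}\big\rVert.
\]
The set $\{T_t\abs{x}:0\le t\le1\}$ is compact in $E$. So the supremum tends to zero as $\eta\to0$, and
\begin{equation}\label{eq:outside}
\limsup_{\eta\to0}\big\lVert V_\eta(I-Q_h)\abs{x}\big\rVert\lesssim h^\theta.
\end{equation}

\emph{Step 2: Short delays are invisible.} Apply Proposition~\ref{prop:zerotwo} with $C=Q_h$. For $\eta<h$, commutativity of the semigroup gives
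\[
T_{1+h-\eta}(T_h-I)x=\frac\eta h\sum_{s\in\{0,\eta,\dots,h-\eta\}}T_{h-\eta-s}(X_n+R_n)T_sx.
\]
The terms containing $R_n$ contribute $O(h^\theta)$. By Proposition~\ref{prop:zerotwo}(iii) and \eqref{eq:refine}, the modulus of the remaining part is at most
\[
(I+T_h)\big(2mh\,T_{1+h-\eta}+T_hV_\eta(I-Q_h)\big)\abs{x}.
\]
We have $mh\lesssim h^\theta$. Use \eqref{eq:below} and let $\eta\to0$. Then \eqref{eq:outside} shows that $\norm{(T_h-I)x}\lesssim h^\theta$, with a constant independent of $x$ and $h$.

\emph{Step 3: Arbitrary times.} Every $t\in(0,h]$ is a finite or infinite sum of distinct numbers $g\le h$ of the form $2^{-k}$. By telescoping and strong continuity,
\[
\norm{T_t-I}\lesssim\sum_{g\le h}\norm{T_g-I}\lesssim h^\theta.
\]
Thus $T$ is norm continuous at $0$, and its generator is bounded.
\end{proof}

\subsection{The size of the generator}

Once the generator is known to be bounded, its norm can be estimated. That some universal estimate of this kind exists was shown in \cite{Glu21} by a filter product argument. The following bound is explicit; we do not claim that the exponent $3$ is optimal.

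\begin{proposition}\label{prop:bound}
Let $T$ be a positive semigroup with bounded generator $A$ on a Banach lattice. Let $M=\sup_{t\le2}\norm{T_t}$, and let $N\ge1$ satisfy $\norm{x}\le N\norm{T_1x}$ for all $x$. Then
\[
\norm{A}\le2^{14}M^2(1+\log N)^3.
\]
\end{proposition}

\begin{proof}
Put $\lambda=\norm{A}$ and $\ell=1+\log N$. We may assume that $\lambda>4\ell$, so that $\rho=(\ell/\lambda)^{1/2}<1/2$. Since $A+\lambda I\ge0$, the exponential series gives
\[
\norm{e^{zA}}\le e^{\lambda(\abs{z}-\operatorname{Re}z)}\norm{T_{\abs{z}}}\qquad(z\in\C).
\]
For $\abs{w}\le\rho$ and $z=1+w$ we have $\abs{z}-\operatorname{Re}z\le\rho^2$. Hence $\norm{e^{wA}}\le N\norm{e^{zA}}\le Me^{2\ell}$.

Take unit vectors $x$ and $x'$, and let $f_j$ be the Taylor polynomial of degree $j=\lceil3\ell\rceil\le4\ell$ of $f(w)=\pair{x'}{e^{wA}x}$. On $[0,\rho/2]$ we have $\abs{f}\le M$ and, by Cauchy's estimates, $\abs{f-f_j}\le Me^{2\ell}2^{-j}\le M$. Markov's inequality for the derivative of a polynomial on this interval yields
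\[
\abs{\pair{x'}{Ax}}=\abs{f_j'(0)}\le\frac{4j^2}{\rho}\cdot2M\le2^7M\ell^{3/2}\lambda^{1/2}.
\]
Taking the supremum over $x$ and $x'$ proves the claim.
\end{proof}

\subsection{One-sided invertibility}

The rotation group shows that jump type cannot be omitted from Theorem~\ref{thm:main}(b). We now show that the cotype assumption cannot be omitted from (c), and that surjectivity of $T_1$ is not enough in the Markov group conjecture.

\begin{example}\label{exa:clocks}
We construct a Markov chain with killing on a disjoint union $\Omega=\bigcup_{k\in\N}\Omega_k$ of finite sets. Each state $v$ is left at a rate $a(v)\ge1$. The set $\Omega_0$ consists of one state, at which the chain is killed at rate $1$.

Suppose that $\Omega_k$ has been defined. For each $v\in\Omega_k$ put $\delta=1/(100\,a(v))$, and add new states $v_1,\dots,v_N$ to $\Omega_{k+1}$, all with rate $N/(1-\delta/2)$. From $v_i$, $i<N$, the chain jumps to $v_{i+1}$. From $v_N$ it jumps to $v$ with probability $1/2$ and is killed otherwise. The time $\tau$ needed to pass through $v_1,\dots,v_N$ has mean $1-\delta/2$ and variance at most $1/N$. Choose $N>k$ so large that $1-\delta\le\tau\le1$ with probability at least $99/100$.

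Every path has finitely many jumps. Let $T$ be the transition semigroup, acting on bounded functions. For $w\in\Omega_k$ and $v\in\Omega_{k'}$ we have $T_t\mathbf 1_{\{w\}}(v)\le2^{k-k'}$. This uniform decay and pointwise continuity show that $T$ restricts to a positive contractive $C_0$-semigroup on $c_0(\Omega)$. Its generator is unbounded, because $T_t\mathbf 1_{\{v\}}(v)=e^{-ta(v)}$ and the rates are unbounded.

Let $\norm{f}_\infty=1$ and $v\in\Omega$. For $0\le s\le\delta$ we have $\abs{T_sf(v)-f(v)}\le1/50$. Conditioning on $\tau$ therefore gives
\[
\abs{T_1f(v_1)-\tfrac12f(v)}\le\tfrac12\cdot\tfrac1{50}+\tfrac32\cdot\tfrac1{100}=\tfrac1{40}.
\]
So $\norm{T_1f}_\infty\ge1/3$, and $T_1$ is bounded below on $c_0(\Omega)$.

The adjoint semigroup on $\ell^1(\Omega)$ is strongly continuous, since it moves the unit vector at $v$ by at most $2(1-e^{-ta(v)})$. Its operator at time $1$ is surjective. After adding an absorbing state for the killed mass, we obtain a Markov $C_0$-semigroup on $\ell^1$ that consists of surjections and has an unbounded generator.
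\end{example}

\subsection{The Niiro--Sawashima theorem in continuous time}\label{subsec:nisa}

We return to long-term behaviour and drop the invertibility assumption. Write $\overline{T}_t=\frac1t\int_0^tT_s\,\mathrm ds$ for the Ces\`aro means. A bounded semigroup $T$ is \emph{quasi-compact} if some $T_t$ has distance less than $1$ from the compact operators. It is \emph{uniformly mean ergodic as a representation} if the norm closed convex hull of $\{T_t:t\ge0\}$ has a zero element \cite[Definition~3.1]{GHK24}. For the rotation group, assertion (a) below holds and the other three fail.

\begin{theorem}\label{thm:nisa}
Let $T$ be a bounded positive $C_0$-semigroup of jump type on $L^p(\mu)$, where $\mu$ is $\sigma$-finite and $1\le p<\infty$. The following assertions are equivalent.
\begin{enumerate}[\upshape(a)]
\item $\overline{T}_t$ converges in operator norm as $t\to\infty$, and $\dim\fix(T)<\infty$.
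\item $T_t$ converges in operator norm to a finite-rank projection as $t\to\infty$.
\item $T$ is quasi-compact.
\item $T$ is uniformly mean ergodic as a representation, and $\dim\fix(T)<\infty$.
\end{enumerate}
In particular, this holds for every bounded positive $C_0$-semigroup on $\ell^p$.
\end{theorem}

For Markov chains on $\ell^1$ the equivalence of (a) and (b) is classical. For general $p$ we combine Proposition~\ref{prop:zerotwo} with a convolution inequality of Weis \cite{Wei98}: if $k\colon[0,\tau]\to\mathscr{L}(L^p(\mu))$ is strongly continuous and takes positive values, then convolution with $k$ has norm at most $\norm{\int_0^\tau k(t)\,\mathrm dt}$ on $L^p(\R;L^p(\mu))$.

\begin{lemma}\label{lem:asymp}
If assertion {\upshape(a)} of Theorem~\ref{thm:nisa} holds, then there are $t_0,h_1>0$ such that $\norm{T_{t_0}(T_h-I)}\le1/2$ for all real $h\in[0,h_1]$.
\end{lemma}

\begin{proof}
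Implicit constants depend only on $T$ and $p$. Let $P=\lim_t\overline{T}_t$. By \cite[Theorem~V.4.10]{EN00} the generator is invertible on $\ker P$. Hence $\norm{\int_0^\tau T_t\,\mathrm dt-\tau P}\lesssim1$ for all $\tau>0$.

Fix $\tau\ge2$ and an integer $r\ge4$. For $0<h\le1$ put $n=\lfloor\tau/h\rfloor$ and $F_h=I-\Delta_h$. The operator $\Delta_h$ is a multiplication operator. The projection $C$ onto the set where its symbol is at least $1/2$ satisfies $T_h\ge C/2$ and $I-C\le2F_h$. Apply Proposition~\ref{prop:zerotwo} with $K=T_h$ to the identity
\[
T_{(n+1)h}(T_h-I)x=\frac1h\int_0^hT_{h-s}(X_n+R_n)T_sx\,\mathrm ds.
\]
Since $\tau/2\le nh\le\tau$, we obtain for $\norm{x}\le1$ that
\[
\norm{T_{\tau+1}(T_h-I)x}\lesssim\frac1r+\frac mn+\frac1\tau\int_0^\tau\big\lVert F_hT_t\abs{x}\big\rVert\,\mathrm dt.
\]
For $1\le t\le\tau$ we have $F_hT_t\abs{x}=\int_0^1F_hT_{t-s}\,T_s\abs{x}\,\mathrm ds$. This is the convolution of the kernel $F_hT_t$ on $[0,\tau]$ with the function $T_s\abs{x}$ on $[0,1]$. Weis's inequality gives
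\[
\Big(\int_1^\tau\big\lVert F_hT_t\abs{x}\big\rVert^p\,\mathrm dt\Big)^{1/p}\lesssim\Big\lVert F_h\int_0^\tau T_t\,\mathrm dt\Big\rVert\lesssim\tau\norm{F_hP}+1.
\]
As $P$ has finite rank, $\norm{F_hP}\to0$ for $h\downarrow0$. By H\"older's inequality,
\[
\limsup_{h\downarrow0}\norm{T_{\tau+1}(T_h-I)}\lesssim\frac1r+\tau^{-1/p}.
\]
It remains to choose $r$ and $\tau$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nisa}]
(b)$\Rightarrow$(c) is clear, and (c)$\Leftrightarrow$(d) is \cite[Theorem~3.19]{GHK24}.

(d)$\Rightarrow$(a): We have $\norm{\overline{T}_t(R-I)}\to0$ for $R=T_s$, hence for all $R$ in the closed convex hull of the semigroup. If $R$ is the zero element, then $\overline{T}_tR=R$, so $\overline{T}_t\to R$.

(a)$\Rightarrow$(b): Let $P=\lim_t\overline{T}_t$, and take $t_0$ and $h_1$ from Lemma~\ref{lem:asymp}. Choose an integer $j$ with $h=t_0/j\le h_1$, and put $K=T_h$. Every unimodular $\lambda\in\sigma(K)$ satisfies
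\[
\abs{\lambda-1}\le\norm{K^j(K-I)}\le1/2.
\]
All powers of $\lambda$ also lie in $\sigma(K)$, because the peripheral spectrum of a positive power-bounded operator is cyclic \cite[Theorem~V.4.9]{Sch74}; see \cite{Dob26} for arbitrary positive operators. So all powers of $\lambda$ are within $1/2$ of $1$, which forces $\lambda=1$.

Suppose that $1\in\sigma(K|_{\ker P})$. Then there are unit vectors $x_i\in\ker P$ with $Kx_i-x_i\to0$. For every integer $N\ge1$ we have $\overline{T}_{Nh}=\overline{T}_h\,\frac1N\sum_{k<N}K^k$, and therefore
\[
\limsup_i\norm{\overline{T}_{Nh}x_i-x_i}=\limsup_i\norm{K^j(\overline{T}_h-I)x_i}\le1/2
\]
by Lemma~\ref{lem:asymp}. This contradicts $\norm{\overline{T}_{Nh}|_{\ker P}}\to0$. Hence $K|_{\ker P}$ has spectral radius less than $1$, and $T_t\to P$ in operator norm.
\end{proof}

\end{document}
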